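\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conj}{Conjecture}
\newcommand{\SUBT}{\mathit{SUBT}}
\newcommand{\LP}{\mathit{OPT}(\SUBT)}

\title{A $9/8$ Bound on the Integrality Gap of the Subtour LP\\ for the 1,2-TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the subtour LP for instances of the traveling salesman problem in which every edge costs 1 or 2. Qian, Schalekamp, Williamson and van Zuylen proved that its integrality gap is at most $5/4$, and conjectured that it equals the known lower bound of $10/9$. We prove an upper bound of $9/8$. More precisely, every instance on $n$ nodes has a tour whose cost exceeds the LP value by at most $n/8$. We also prove the conjectured bound of $10/9$ whenever the edges of cost 1 contain no cycle of length five, and this bound is tight for that class. The conjecture remains open for general instances.
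\end{abstract}

\section{Introduction}

In the symmetric traveling salesman problem (TSP) we are given a set $V$ of $n\ge 3$ nodes and a cost $c(e)$ for each edge $e$ of the complete graph on $V$. We look for a cheapest \emph{tour}, that is, a cycle through all the nodes. The standard lower bound on its cost is the \emph{subtour LP} of Dantzig, Fulkerson and Johnson~\cite{DFJ}. Write $\delta(S)$ for the set of edges that leave $S\subseteq V$, and $x(F)$ for $\sum_{e\in F}x(e)$. The LP is
\[
(\SUBT)\qquad
\begin{array}{lll}
\text{Min} & \sum_e c(e)x(e)\\[3pt]
\text{subject to:} & x(\delta(v))=2, & \forall v\in V,\\
& x(\delta(S))\ge 2, & \forall\, \emptyset\ne S\subsetneq V,\\
& 0\le x(e)\le 1, & \forall e.
\end{array}
\]
We denote its value by $\LP$. The \emph{integrality gap} on a class of instances is the supremum of the ratio between the cost of an optimal tour and $\LP$. For metric costs the gap is at least $\tfrac43$, which is conjectured to be the truth (see Goemans~\cite{Goemans}). Wolsey's upper bound of $\tfrac32$~\cite{Wolsey} stood until Karlin, Klein and Oveis Gharan~\cite{KKO} lowered it by a small constant.

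This paper concerns the 1,2-TSP, in which every cost is 1 or 2. Papadimitriou and Yannakakis~\cite{PY} gave a $\tfrac76$-approximation algorithm for this problem, and Berman and Karpinski~\cite{BK} improved the ratio to $\tfrac87$. Very recently, Zhong~\cite{Zhong} showed that local search achieves $\tfrac{11}{10}+\epsilon$. These guarantees are relative to an optimal tour, and they do not bound the integrality gap.

The best lower bound known on the gap for the 1,2-TSP is $\tfrac{10}9$ (see Williamson~\cite{Williamson}). It comes from an instance on nine nodes whose edges of cost 1 form two triangles joined by three disjoint paths of length two. The LP value is 9, and an optimal tour costs 10. Qian, Schalekamp, Williamson and van Zuylen~\cite{QSWZ} conjectured that no instance is worse. They proved an upper bound of $\tfrac54$ in general, of $\tfrac{26}{21}$ if $\LP<n+\tfrac12$, and of $\tfrac76$ if an optimal solution is an extreme point of the fractional 2-matching polytope. Mnich and M\"omke~\cite{MM} studied the LP with its value rounded up to an integer. For that relaxation they obtained $\tfrac54$ in general and $\tfrac76$ for half-integral optima. They also proved the conjecture when $\LP=n$ and the support of an optimal solution has maximum degree three. To our knowledge, $\tfrac54$ has remained the best general bound.

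We show that every instance of the 1,2-TSP has a tour of cost at most
\[
\LP+\min\Bigl\{\frac n8,\ \frac{n+\nu}9\Bigr\},
\]
where $\nu$ is the largest number of node-disjoint 5-cycles among the edges of cost 1 in the support of an optimal LP solution. Since $\LP\ge n$, the integrality gap is at most $\tfrac98$, with no assumption on the instance. When $\nu=0$ we get the conjectured bound of $\tfrac{10}9$. The nine-node instance has no 5-cycle of cost-1 edges, so this second bound is tight. We do not prove the conjecture in general.

Qian et al.\ first compute a 2-matching and then pay for merging its cycles. We instead modify the fractional solution, and round it only when no short cycle can appear. We keep the subtour constraints for sets of at most four nodes. For a set $S$ spanned by a cycle of length five to eight, we require only $x(\delta(S))\ge1$. Whenever one of these constraints becomes tight, the set can be replaced by degree constraints. For a small set this loses nothing. For a longer cycle it costs one end of a path, which is half of what the cycle would cost as a separate component. In the end only degree constraints matter, so there is a half-integral solution, and we round that.

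Several ingredients have earlier sources. A cycle can be absorbed through any one edge that leaves it, and this observation underlies the algorithm of~\cite{PY}. Shrinking tight sets is a standard tool for the subtour LP~\cite{PR}, and squares are shrunk in algorithms for square-free 2-matchings~\cite{Pap}. The overall scheme is in the spirit of iterative relaxation~\cite{LRS}. Our treatment of the final half-integral solution follows Qian et al.: Lemma~\ref{lem:canon} uses their exchanges, and Lemma~\ref{lem:cycle} is a weighted version of their lemma on odd cycles.

Section~\ref{sec:prelim} describes the shrinking procedure. In Section~\ref{sec:nofive} we round its output and obtain the bound in terms of $\nu$. Section~\ref{sec:main} adds constraints for adjacent 5-cycles and proves the bound of $\tfrac98$. Section~\ref{sec:conc} discusses what is left of the conjecture. One family of instances on 15 nodes needs a separate argument, which is given in Appendix~\ref{app:triple}.

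\section{Preliminaries and a shrinking procedure}\label{sec:prelim}

Fix an optimal solution of $(\SUBT)$, and let $G$ be the graph on $V$ formed by the edges of cost 1 in its support. We replace the edges of cost 2 by \emph{stubs}, which are edges with only one endpoint. Every node gets two stubs, and they share equally the value of the edges of cost 2 at that node. From now on an edge is either an edge of $G$ or a stub, and $\delta(S)$ includes the stubs at the nodes of $S$. The resulting vector $x_0$ satisfies
\begin{equation}\label{eq:start}
0\le x_0\le1,\qquad x_0(\delta(v))=2\quad(v\in V),\qquad x_0(\delta(S))\ge2\quad(\emptyset\ne S\subsetneq V).
\end{equation}
Let $\sigma(x)$ be the total value of a vector $x$ on the stubs, and let $\sigma_0=\sigma(x_0)$. Then $\LP=n+\sigma_0/2$.

A \emph{path cover} is a set of node-disjoint paths in $G$ that together contain every node. Each path has two \emph{ends}, even if it consists of one node. A cover with $p$ paths extends to a tour of cost at most $n+p$. Therefore
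\begin{equation}\label{eq:ends}
\text{a path cover with at most $\sigma_0+r$ ends gives a tour of cost at most $\LP+\tfrac r2$.}
\end{equation}
If $n\le4$, every solution of $(\SUBT)$ is a convex combination of tours. If $G$ is Hamiltonian, there is a tour of cost $n$. So we assume throughout that $n\ge5$ and that $G$ is not Hamiltonian.

Call a set of nodes \emph{cappable} if it is the node set of a cycle of $G$ of length between five and eight. A \emph{shrinking} consists of a partition of $V$ into \emph{blocks} and a set of \emph{live} edges, none of which joins two nodes of the same block. We consider vectors $x$ with values in $[0,1]$ that are zero outside the live edges. Each block $B$ is of one of the following kinds, and places constraints on $x$.
\begin{itemize}
\item A \emph{singleton} has one node. We require $x(\delta(B))=2$.
\item A \emph{link} has three or four nodes, partitioned into \emph{classes}. If it has three nodes, each node is its own class. Any two nodes that lie in different classes and are incident to live edges must be the ends of a Hamiltonian path of $G[B]$. We require $x(\delta(B))=2$, and that the edges at each class have total value at most 1.
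\item A \emph{cap} is a cappable set. We require $x(\delta(B))=1$.
\end{itemize}
We call $x$ \emph{feasible} if it satisfies these constraints and $\sigma(x)\le\sigma_0$. The feasible vectors form a polytope. Separately, we consider the following \emph{cut conditions}, in which $S$ ranges over the unions of two or more blocks:
\begin{align}
x(\delta(S))&\ge2 &&\text{if } |S|\in\{3,4\},\tag{C1}\\
x(\delta(S))&\ge1 &&\text{if $S$ is cappable.}\tag{C2}
\end{align}
A shrinking is \emph{valid} if some feasible vector satisfies its cut conditions. By (\ref{eq:start}) and our assumptions on $n$ and $G$, the partition into singletons, with all edges live, is valid.

\begin{lemma}\label{lem:shrink}
If a feasible vector $x$ satisfies all cut conditions, and one of them with equality, then there is a valid shrinking with fewer blocks.
\end{lemma}

\begin{proof}
Let $S$ be a smallest set whose condition is tight. Make $S$ a block. Remove from the live edges those of value 0 and those that join two nodes of $S$. This changes neither $\sigma(x)$ nor the value of the cut around any union of new blocks. So it suffices to show that $S$ is a block of one of the permitted kinds whose constraints hold.

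If the tight condition is (C2), then $S$ is a cap. Otherwise $x(\delta(S))=2$, and we show that $S$ is a link. For $a\in S$, let $d(a)$ be the total value of the edges of $\delta(S)$ at $a$.

Suppose that $S$ consists of three singletons $a_1,a_2,a_3$. The edges inside $S$ have total value 2, so $d(a_1)=x(a_2a_3)\le1$, and similarly for the other nodes. If $d(a_1)$ and $d(a_2)$ are positive, then $a_1a_3a_2$ is a path in $G$, as required.

Suppose that $S$ consists of a link $N$ and a singleton $v$. The edges between them have total value 1. We take $N$ and $\{v\}$ as the new classes, and each has value 1. If $a\in N$ and $d(a)>0$, then the old class of $a$ sends less than 1 to $v$. Hence a node in another class of $N$ has a live edge to $v$, which gives a Hamiltonian path of $G[S]$ from $a$ to $v$.

Finally, suppose that $S$ consists of four singletons. By the choice of $S$, each $a\in S$ satisfies $2<x(\delta(S\setminus\{a\}))=4-2d(a)$. Thus $d(a)<1$, and $a$ has at least two neighbors in $S$. It follows that $G[S]$ contains a cycle $a_1a_2a_3a_4$. Consecutive nodes of this cycle are the ends of a Hamiltonian path. So are $a_1$ and $a_3$, if $a_2a_4$ is an edge of $G$. If it is not, then every edge inside $S$ meets $\{a_1,a_3\}$. These edges have total value 3, so $d(a_1)+d(a_3)\le1$, and we make $\{a_1,a_3\}$ a class. In the same way, we make $\{a_2,a_4\}$ a class if $a_1a_3$ is not an edge of $G$. Each remaining node is its own class.
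\end{proof}

\begin{lemma}\label{lem:final}
There is a valid shrinking in which every feasible vector satisfies the cut conditions.
\end{lemma}

\begin{proof}
Take a valid shrinking with the fewest blocks, and a feasible $x$ that satisfies its cut conditions. Suppose that a feasible $x'$ violates one. By continuity, the segment from $x$ to $x'$ contains a point at which all conditions hold and one is tight. This point is feasible, so Lemma~\ref{lem:shrink} gives a contradiction.
\end{proof}

Fix such a shrinking. The constraints of its blocks are degree constraints in an auxiliary multigraph $H$. A singleton becomes a vertex of demand 2, and a cap becomes a vertex of demand 1. A link with $k$ classes becomes $k$ vertices of demand 1, one for each class, each joined by an auxiliary edge to a central vertex of demand $k-2$. Live edges are attached to the vertices that represent their endpoints. A vector satisfies the constraints of the blocks exactly when it extends to the auxiliary edges, with values in $[0,1]$, so that the total value at each vertex equals its demand. The extension is unique, and we identify the vector with it.

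Call a vector \emph{basic} if its fractional edges all have value $\tfrac12$ and form vertex-disjoint odd cycles in $H$. In particular, its stubs have integer values. We refer to these cycles as its \emph{odd cycles}.

As for fractional 2-matchings~\cite{Balinski}, every extreme point of the degree constraints is basic. Indeed, a vertex that meets a fractional edge meets at least two. The columns of the fractional edges are linearly independent, so there are no more such edges than vertices that meet them. Hence these edges form disjoint cycles. The cycles are odd by independence, and consecutive values on them sum to 1.

An extreme point that minimizes $\sigma$ is therefore basic and feasible. Among all basic feasible vectors, we call one with the fewest fractional edges in $H$ \emph{canonical}. A singleton on an odd cycle has exactly one edge of value 1, which we call its \emph{tooth}.

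\begin{lemma}\label{lem:canon}
In a canonical vector, no tooth is a stub, and no tooth joins two singletons that both lie on odd cycles.
\end{lemma}

\begin{proof}
Let $u$ be a vertex of an odd cycle. If we give the edges of the cycle the values 0 and 1 alternately, starting and finishing at $u$, then every other vertex keeps its total. The total at $u$ goes up by 1 or down by 1, as we choose. We call this \emph{rounding the cycle up} or \emph{down at $u$}.

If the tooth of $u$ is a stub, set it to 0 and round the cycle up at $u$. If a tooth joins singletons $u$ and $v$ on different odd cycles, set it to 0 and round the cycles up at $u$ and $v$. If $u$ and $v$ lie on the same cycle, one of the two arcs between them has odd length. This length is at least three, because $G$ is simple. Give this arc the values $1,0,\dots,0,1$, and give the tooth the value $\tfrac12$. In each case we get a basic feasible vector with fewer fractional edges.
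\end{proof}

\section{A tight bound if there are no cycles of length five}\label{sec:nofive}

Fix a canonical vector $x$. By Lemma~\ref{lem:final}, it satisfies the cut conditions. We divide the edges of positive value at each block into \emph{slots}. An edge of value 1 forms a slot by itself. The two edges by which an odd cycle enters and then leaves the block also form a slot. A cap has one slot, and a singleton or link has two. The two slots of a link meet no common class, because the vertex of a class has demand 1.

Let $\Gamma$ be the graph whose vertices are the slots. Its edges are the live edges of positive value, together with a \emph{through edge} between the two slots of each singleton and each link. Each passage of an odd cycle through a link uses one or three vertices of $H$. So the odd cycles of $x$ become disjoint odd cycles of $\Gamma$. They have length at least three, since no live edge joins a block to itself.

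A \emph{rounding} is a set $M$ of edges of $\Gamma$, other than through edges, that meets each slot at most once and forms no cycle together with the through edges. A slot is \emph{exposed} if $M$ does not meet it.

A rounding gives a path cover as follows. In each slot choose one edge, namely the edge of $M$ if there is one. Traverse each link by a Hamiltonian path between its two chosen edges. Traverse each cap by a Hamiltonian path that starts at its chosen edge. Then join these paths and the singletons by the edges of $M$. The cover has one end for each stub in $M$, one for each exposed slot, and one for each cap. Note that $M$ contains at most $\sigma_0$ stubs.

We begin with the edges of value 1. Suppose that they form a cycle together with the through edges. The blocks on it make up a set $S$ that is spanned by a cycle of $G$ and has $x(\delta(S))=0$. By (C1) and (C2) we have $|S|\ge9$, and we call the cycle \emph{long}. Let $M_0$ be the rounding that consists of all edges of value 1, except for one edge of each long cycle. Its exposed slots are the slots of the odd cycles, and two slots on each long cycle.

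We will extend $M_0$ on one odd cycle at a time. Let $M$ be a rounding, and let $Z$ be an odd cycle whose slots are all exposed. Each slot of $Z$ is an end of a maximal path, possibly trivial, made of edges of $M$ and through edges. Call the slot \emph{closed} if the other end of this path is a different slot of $Z$, and \emph{open} otherwise.

\begin{lemma}\label{lem:cycle}
Suppose that the slots of $Z$ have weights of at least $\omega>0$, that the closed slots have weights of at least $\tfrac32$, and that the total weight $W$ is at least $3+\omega$. Then $M$ can be extended by edges of $Z$ to a rounding that leaves at most $W/(3+\omega)$ slots of $Z$ exposed.
\end{lemma}

Before proving the lemma, we use it to derive the first of our two bounds. A \emph{pentagon} is the node set of a 5-cycle of $G$, so $\nu$ is the largest number of disjoint pentagons.

\begin{theorem}\label{thm:nine}
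Every instance of the 1,2-TSP has a tour of cost at most $\LP+(n+\nu)/9$.
\end{theorem}

\begin{proof}
Give every node weight 1, and give one extra unit to each cap that is a pentagon. The total weight is at most $n+\nu$. By (\ref{eq:ends}), it suffices to find a rounding in which we can charge $\tfrac92$ to every cap and every exposed slot.

Each cap pays $\tfrac92$ for itself and puts the rest of its weight, at least $\tfrac32$, on its slot. Each singleton and each link divides its weight equally between its two slots. Next, each slot that belongs to a singleton and lies on an odd cycle takes $\tfrac12$ from each of the two slots joined by the tooth of that singleton. By Lemma~\ref{lem:canon} both of these slots exist, and no slot gives twice. The slots that give lie neither on odd cycles nor on long cycles.

A long cycle has weight at least 9, which pays for its two exposed slots. Every slot on an odd cycle now has weight at least $\tfrac32$. Starting from $M_0$, we apply Lemma~\ref{lem:cycle} with $\omega=\tfrac32$ to each odd cycle in turn. Each odd cycle then pays for its own exposed slots.
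\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cycle}]
The path that ends at an open slot does not change until we add an edge at that slot. Hence an edge of $Z$ between two exposed slots can create a cycle only if both slots are closed. If no two closed slots are adjacent on $Z$, we can therefore add a matching that covers all slots but one. This suffices, because $W\ge3+\omega$.

Suppose now that two closed slots are adjacent. Closed slots come in pairs and $Z$ is odd, so some slot is open. We can thus number the slots $u_1,\dots,u_\ell$ along $Z$ so that $u_1$ and $u_2$ are closed and $u_\ell$ is open. Start with $i=1$, and repeat the following step while $i<\ell$.

If $u_iu_{i+1}$ creates no cycle, add it and increase $i$ by 2. Otherwise $u_i$ and $u_{i+1}$ are the two ends of one path. They are both closed, so $i+2\le\ell$, and $u_{i+1}u_{i+2}$ creates no cycle. Add this edge and leave $u_i$ exposed. Charge it to $u_i,u_{i+1},u_{i+2}$, which weigh at least $3+\omega$, and increase $i$ by 3.

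We are done unless the process stops with $i=\ell$. In that case, if the first step added $u_1u_2$, we charge the exposed slot $u_\ell$ to $u_\ell,u_1,u_2$. Otherwise $u_1$ is exposed, and we add $u_\ell u_1$.
\end{proof}

The cycles of cost-1 edges in the nine-node instance have lengths 3, 6, 7 and 8. So Theorem~\ref{thm:nine} has the following consequence.

\begin{corollary}
On the instances of the 1,2-TSP in which the edges of cost 1 contain no cycle of length five, the integrality gap of the subtour LP is exactly $\tfrac{10}9$.
\end{corollary}

Since $\nu\le n/5$, the theorem also bounds the gap on all instances by $\tfrac{17}{15}$. We improve this in the next section.

\section{An upper bound of $\tfrac98$ on the integrality gap}\label{sec:main}

We now charge 4 for each end, and give no extra weight to pentagons. A cap that is a pentagon then has weight 1 left for its slot. We can use Lemma~\ref{lem:cycle} with $\omega=1$, provided that every odd cycle weighs at least 4. This can fail only for a triangle through two or three such caps. We deal with these triangles by adding cut conditions.

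A \emph{double} is the union of two disjoint pentagons that are joined by an edge of $G$. An \emph{apex} of a double is a node outside it that has a neighbor in each of its two pentagons. If a set splits into pentagons in several ways, we regard these as different doubles. A \emph{triple} is the union of three disjoint pentagons, every two of which are joined by an edge of $G$.

A double has a Hamiltonian path. Hence a triple can be covered by two paths, one of which starts at any prescribed node. The case in which $V$ itself is a triple is settled by the following lemma, which we prove in Appendix~\ref{app:triple}.

\begin{lemma}\label{lem:triple}
If $V$ is a triple, then there is a tour of cost at most $\LP+n/8$.
\end{lemma}

Assume from now on that $V$ is not a triple. We extend the definitions of Section~\ref{sec:prelim} in three ways.

First, triples are now cappable. They may be caps, and (C2) applies to them.

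Second, we allow a new kind of block, the \emph{switch}. Its live edges are divided into two \emph{sides}. We require that the two sides have the same total value, and that this value is at most 1. A switch is made from a double $R$ and an apex $v$ of $R$ in one of two ways.
\begin{itemize}
\item A \emph{small switch} has node set $R$. Its first side has at most one edge, and that edge goes to $v$. No edge of its second side goes to $v$.
\item A \emph{large switch} has node set $R\cup\{v\}$. Its first side consists of the live edges at $v$, and its second side consists of those at $R$.
\end{itemize}
No edge may be in the first side of two small switches.

Third, we add a cut condition. Let $x(R,v)$ be the total value of the edges between $R$ and $v$. For every double $R$ that is a union of two or more blocks, and every apex $v$ of $R$ that lies in a singleton or a link, the condition is
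\begin{equation}
x(\delta(R))\ge2\min\{1,\,x(R,v)\}.\tag{C3}
\end{equation}
This condition is not convex, but the proof of Lemma~\ref{lem:final} only needs its two sides to be continuous in $x$.

\begin{lemma}\label{lem:extend}
Lemmas~\ref{lem:shrink} and~\ref{lem:final} hold for the extended definitions.
\end{lemma}

\begin{proof}
The partition into singletons is still valid, by (\ref{eq:start}) and because $V$ is not a triple. If (C1) or (C2) is tight, we proceed as before. This does not change the quantities in any condition (C3) that still applies.

Suppose that (C3) is tight for $R$ and $v$, and let $m=x(R,v)$. If $m\le1$, then $x(\delta(R))=2m$. Move all the value between $R$ and $v$ onto one of the live edges between them, if there is any, and remove the others from the live edges. The constraints of the block of $v$ still hold. We make $R$ a small switch, and both of its sides have value $m$. Since $v$ does not lie in a switch, the edge to $v$ belongs to no other switch.

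If $m>1$, then $x(\delta(R))=2$. Moreover $v$ is a singleton, because the edges at a node of a link have total value at most 1. We make $R\cup\{v\}$ a large switch, and both of its sides have value $2-m$.

In both cases the edges inside the new block cease to be live, the number of blocks drops, and $\sigma(x)$ is unchanged. Every cut condition of the new shrinking was a condition of the old one, and the quantities in it are unchanged. This proves Lemma~\ref{lem:shrink}, and Lemma~\ref{lem:final} follows as before.
\end{proof}

Fix a shrinking as in Lemma~\ref{lem:final}. In $H$ we represent a switch by two vertices of demand 1, one for each side, joined by an \emph{idle edge}. Canonical vectors are defined as before, and Lemma~\ref{lem:canon} holds with the same proof. Fix a canonical $x$. We say that an odd cycle \emph{touches} a side if it contains the vertex of that side, or contains a singleton whose tooth belongs to that side.

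\begin{lemma}\label{lem:touch}
The two sides of a switch are not touched by two different odd cycles.
\end{lemma}

\begin{proof}
If they are, then the idle edge has value 0. Raise it to 1, and treat each side as follows. If its vertex lies on the odd cycle, round that cycle down at this vertex. Otherwise set the tooth to 0 and round the cycle up at the singleton. The result is basic and feasible, and it has fewer fractional edges.
\end{proof}

In $\Gamma$, each side of a switch is one slot, and there is no through edge between the two. The idle edge belongs to $\Gamma$ if its value is positive, and a rounding may use it.

In the path cover given by a rounding $M$, a switch accounts for two ends. To see this, suppose first that the idle edge is in $M$. Then we cover the switch by a Hamiltonian path. Otherwise we choose a live edge in each of its slots, as before. The edge of the second side meets one of the two pentagons, and we traverse that pentagon starting from this edge. We traverse the other pentagon starting from a neighbor of the apex $v$, and attach it to $v$. In a small switch this attachment takes the place of the edge of the first side, and we omit it if that slot is exposed. The replaced edge also ends at $v$, so the block of $v$ is not affected.

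Thus the cover has one end for each stub in $M$ and each exposed slot. In addition it has two ends for each switch, three for each cap that is a triple, and one for each other cap.

\begin{theorem}\label{thm:main}
Every instance of the 1,2-TSP has a tour of cost at most $\LP+n/8$. In particular, the integrality gap of the subtour LP for the 1,2-TSP is at most $\tfrac98$.
\end{theorem}

\begin{proof}
Give every node weight 1. By (\ref{eq:ends}), it suffices to charge 4 to every end that does not come from a stub. Each cap and each switch pays for its own ends. Every block then divides its remaining weight equally among its slots, with the following result.
\begin{center}
\begin{tabular}{|l|c|}
\hline
Block & Weight per slot\\
\hline
singleton & $1/2$\\
pentagon cap, small switch & $1$\\
link with three nodes, large switch & $3/2$\\
link with four nodes, any other cap & at least $2$\\
\hline
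\end{tabular}
\end{center}
As in the proof of Theorem~\ref{thm:nine}, each slot of a singleton that lies on an odd cycle takes $\tfrac12$ from both slots of the tooth, and so reaches weight $\tfrac32$. After that, if exactly one slot of a switch lies on an odd cycle, it takes whatever is left on the other slot. Long cycles again pay for their own exposed slots. Every slot on an odd cycle now has weight at least 1, so an odd cycle of weight less than 4 is a triangle. We call such a triangle \emph{light}.

\medskip\noindent\emph{The structure of a light triangle.}
Suppose that a triangle contains exactly one slot of some switch. By Lemma~\ref{lem:touch}, the other slot lies on no odd cycle, and it can only have given weight to a singleton on the same triangle. If it did, the slots of the triangle weigh at least $\tfrac32$, $\tfrac32$ and 1. If it did not, they weigh at least 2, 1 and 1. So the triangle is not light.

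Now let $Z$ be light. At least two of its slots have weight 1. By the previous paragraph, $Z$ contains either the slots of two pentagon caps or both slots of a small switch. In both cases these two slots make up a double $R$. The third slot $s$ has weight at most $\tfrac32$ and does not belong to a switch. So it belongs to a pentagon cap, a singleton, or a link with three nodes. The only edges of positive value in $\delta(R)$ are the two edges of $Z$ at $s$, so $x(\delta(R))=1$.

Suppose that $s$ belongs to a pentagon cap $Q$. Then $Q$ is adjacent to both pentagons of $R$; if $R$ is a switch, this holds because $Q$ contains the apex. Hence $R\cup Q$ is a triple with $x(\delta(R\cup Q))=0$, which contradicts (C2).

So $s$ belongs to a singleton or a link. Suppose that its two edges end at the same node $v$ of that block. This is impossible if $R$ is a small switch, by the definition of its sides. If $R$ consists of two caps, then $v$ is an apex with $x(R,v)=1$, which contradicts (C3).

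We conclude that $s$ belongs to a link $N=\{a_1,a_2,a_3\}$, and that its two edges end at different nodes, say $a_1$ and $a_2$. The other slot $s'$ of $N$ then has all its edges at $a_3$. In particular, $s'$ does not lie on a light triangle. The Hamiltonian path of $G[N]$ from $a_1$ to $a_3$ shows that $a_1a_2$ is an edge of $G$. We call $s'$ the \emph{donor} of $Z$. Different light triangles have different donors.

\medskip\noindent\emph{Moving weight from the donors.}
For each light triangle $Z$, move weight $\tfrac12$ from $s'$ to $s$. Now $Z$ has weight 4. If $s'$ lies on an odd cycle, it is left with weight 1. It is open in every rounding that exposes the slots of its cycle, because its path ends at $s$ or at a slot of $R$. Slots of caps and switches are always open as well, since they have no through edge. Thus every slot on an odd cycle has weight at least 1, and those of weight less than $\tfrac32$ are always open.

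Call an odd cycle \emph{exceptional} if its weight is now less than 4. An exceptional cycle $Z'$ is a triangle that contains a donor. Choose one donor $s'$ on it, and let $Z$, $R$, $N$ and $s$ be as above. Let $y$ and $y'$ be the other slots of $Z'$. One of them has weight less than $\tfrac32$, so it is open. The pairs $(Z,Z')$ chosen in this way are disjoint.

\medskip\noindent\emph{Rounding.}
Start from $M_0$. For each chosen pair $(Z,Z')$, add the edge $yy'$ of $Z'$ and the edge of $Z$ between the two slots of $R$. Each of these edges has an open end, so no cycle arises. The slots $s$ and $s'$ stay exposed. To every other odd cycle we apply Lemma~\ref{lem:cycle} with $\omega=1$, and its weight pays for its exposed slots.

It remains to remove the two ends that come from $s$ and $s'$ in each chosen pair. In the path cover, $R$ and $N$ would each form a path of their own. We build the cover differently. In place of $yy'$ we use the other two edges of $Z'$, which connect $y$ to $y'$ through the node $a_3$. In place of the edge between the slots of $R$ we use the other two edges of $Z$. Together with $a_1a_2$, they make $R\cup\{a_1,a_2\}$ into a single path. Every slot outside the dissolved links $N$ still uses at most one of its edges, so its block can be traversed as before, and no cycle arises. Each pair saves one path, and hence two ends. All remaining ends that do not come from stubs have been paid for.
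\end{proof}

\begin{remark}
The proofs give polynomial-time algorithms. Maintain a valid shrinking and a feasible $x$ that satisfies its cut conditions. Compute a basic feasible $x'$, and apply the exchanges of Lemmas~\ref{lem:canon} and~\ref{lem:touch} as long as possible. If $x'$ satisfies the cut conditions, round it. Otherwise move $x$ towards $x'$ until a condition becomes tight, and shrink. There are at most $n$ rounds, and the conditions involve only sets of bounded size. Each round increases the common denominator of $x$ by at most a constant factor.
\end{remark}

\section{Conjectures and conclusions}\label{sec:conc}

The integrality gap of the subtour LP for the 1,2-TSP lies between $\tfrac{10}9$ and $\tfrac98$. Theorem~\ref{thm:nine} suggests the following additive form of the conjecture of Qian et al.

\begin{conj}
Every instance of the 1,2-TSP on $n$ nodes has a tour of cost at most $\LP+n/9$.
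\end{conj}

Our analysis stops at $\tfrac98$ because of a triangle in $\Gamma$ that consists of one pentagon cap and two slots of weight $\tfrac32$. It produces two ends and has only eight units of weight to pay for them. One could try to exclude it by a condition like (C3). The natural way to shrink at that point, however, raises the value of an edge outside the pentagon, and this can violate other cut conditions. We have not been able to overcome this difficulty.

\appendix
\section{Proof of Lemma~\ref{lem:triple}}\label{app:triple}

Here $n=15$ and two paths cover $V$, so there is a tour of cost at most 17. This proves the lemma if $\sigma_0\ge\tfrac14$. Assume that $\sigma_0<\tfrac14$. We show that $G$ has a Hamiltonian path, which gives a tour of cost at most 16. Suppose that it has none.

Deleting $k\ge1$ nodes from $G$ leaves at most $k$ components. Indeed, each component $K$ has $x_0(\delta(K))\ge2$, and these values sum to at most $2k+\sigma_0$.

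Let $Q$ be any of the three pentagons, and let $Q'$ and $Q''$ be the other two. Let $A$ be the set of nodes of $Q$ with a neighbor in $Q'$, and let $B$ be the set of those with a neighbor in $Q''$. Both sets are nonempty. No Hamiltonian path of $G[Q]$ runs from $A$ to $B$, since it would extend to a Hamiltonian path of $G$. In particular, no edge of the 5-cycle on $Q$ joins a node of $A$ to a node of $B$.

Since $G$ has no cut node, $|A\cup B|\ge2$. We can therefore write the 5-cycle as $q_1q_2q_3q_4q_5$ with $q_1\in A$ and $q_3\in B$. Then $q_2\notin A\cup B$. A chord at $q_2$ would give one of the paths $q_1q_5q_4q_2q_3$ and $q_1q_2q_5q_4q_3$. Hence $q_2$ has degree two in $G$.

Deleting $q_1$ and $q_3$ isolates $q_2$ and leaves at most two components. So $q_4$ or $q_5$ lies in $A\cup B$. We have $q_4\notin A$ and $q_5\notin B$. After exchanging the roles of $Q'$ and $Q''$ and reflecting the cycle if necessary, we may assume that $q_4\in B$. The argument above, applied to $q_1$ and $q_4$, shows that $q_5$ also has degree two. Moreover $A=\{q_1\}$, because every other node of $Q$ is next to $q_3$ or $q_4$ on the cycle.

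The degree constraints at $q_2$ and $q_5$ now give $x_0(q_1q_2)+x_0(q_1q_5)\ge2-\sigma_0$. Hence the edges between $Q$ and $Q'$, which all meet $q_1$, have total value at most $\sigma_0$.

Thus each pentagon is joined to one of the other two by a total value of at most $\sigma_0$. At least two of the three pairs of pentagons must be joined in this way, and two such pairs share a pentagon. The cut around that pentagon, stubs included, has value at most $3\sigma_0<2$. This contradicts (\ref{eq:start}). \qed

\end{document}
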